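\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Convexity of crystals on a table]{The convexity of stable anisotropic sessile drops and its application to crystals on a table}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every minimizer of
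\[
\int_{\partial^*E\cap\{x_3>0\}}\phi(\nu)\,d\cH^2+\omega\,\cH^2(\partial^*E\cap\{x_3=0\})+\int_E x_3\,dx
\]
among the subsets of the upper half-space of $\R^3$ with given volume is convex. The surface tension $\phi$ is an arbitrary convex one, possibly crystalline and without symmetries. The volume is arbitrary, and $\omega$ is any wetting coefficient in the natural range. This settles the convexity problem for a crystal on a table in the physical dimension. For smooth elliptic tensions we show, more generally, that every stable equilibrium is convex, with no assumption on its topology or on the contact angle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The shape of a crystal resting on a horizontal plane under gravity is a classical subject in the calculus of variations. Writing $x=(x',t)\in\R^2\times\R$, $\HH=\{t>0\}$ and $\Pi=\{t=0\}$, the model is
\begin{equation}\label{eq:Pb}
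\min\Big\{\int_{\partial^*E\cap\HH}\phi(\nu)\,d\cH^2+\omega\,\cH^2(\partial^*E\cap\Pi)+\int_E t\,dx\ :\ E\subset\HH,\ |E|=V\Big\}.
\end{equation}
Here $E$ is a set of finite perimeter with outer normal $\nu$, and $V>0$. The surface tension $\phi$ is convex, positively $1$-homogeneous and positive away from the origin, and $-\phi(e_3)<\omega\le\phi(-e_3)$. The gravitational constant has been absorbed into $\phi$ and $\omega$.

\medskip

Our purpose is to show that all minimizers of \eqref{eq:Pb} are convex. The problem goes back to Avron, Taylor and Zia \cite{ATZ}, who solved its planar version (see also \cite{Ta}). It is the gravitational counterpart, with a wetting term, of Almgren's question on crystals in convex potentials (see \cite{Mc}).

\medskip

There are two main obstacles. The first is topological. For a general $\phi$ neither symmetrization nor reflection is available, and the crystal may overhang its base, so nothing obvious prevents its boundary from having handles. Stability limits the number of nodal domains of the horizontal components of $\nu$. Information of this type does not determine the genus, as Ghomi's torus with connected shadows shows \cite{Gh}.

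The second obstacle is the lack of regularity. For a crystalline $\phi$ there is no classical Euler--Lagrange equation. An approximation by smooth tensions produces one convex minimizer and says nothing about the others.

\medskip

We deal with the first obstacle by testing the second variation with $h(\nu)-x\cdot\nu$, where $h$ is the support function of a Minkowski average of upper caps of the Wulff shape. When $h$ is a multiple of $\phi$, this is the test function of Barbosa--do Carmo \cite{BdC} and Palmer \cite{Pa}, which is enough for weak gravity. For strong gravity we choose the average so that it reproduces the profile of a planar puddle. Once handles are excluded, a nodal argument of the kind used in \cite{CC} gives global coordinates on the surface. In these coordinates the height of the anisotropic normal solves a scalar elliptic equation. We then apply a $P$-function argument in the spirit of \cite{PP} and the sliding method \cite{BN}.

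For the second obstacle we show that non-convex minimizers cannot accumulate at a convex one. We trap an approximate minimizer between two convex bodies. The outer one is its convex hull, which is a subsolution as in \cite{ALL,DG}. An estimate of Alexandrov--Bakelman--Pucci type shows that a gap between the two bodies costs a fixed amount of surface energy.

\medskip

Let us compare with what is known. In the isotropic case the minimizers are axially symmetric and convex \cite{GT,We,Fi}. The closest result to ours is due to Baer \cite{Ba}. He proved convexity in every dimension when the horizontal sections of the Wulff shape are homothetic, under some further conditions on its profile. Without gravity the minimizer is the Winterbottom shape \cite{Wi}, and rigidity results for smooth critical points are found in \cite{GX,JWXZ,LX}.

For convex potentials without a table, the planar case is studied in \cite{Mc}, small volumes in \cite{FM} and large volumes in \cite{CaCh}. Connectedness is proved in \cite{DG} for smooth elliptic tensions. For such tensions \cite{IK} gives an alternative in $\R^3$, which yields convexity under a lower bound on a stability modulus. As far as we know, the convexity of the minimizers of \eqref{eq:Pb} for all volumes was open even for smooth $\phi$. We do not address uniqueness, nor potentials other than gravity.

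\medskip

Section \ref{sec:prel} collects the geometric tools and the regularity theory. Section \ref{sec:stable} treats stable equilibria for smooth tensions, and Section \ref{sec:general} treats \eqref{eq:Pb} in general. An elementary inequality and the construction of a barrier are postponed to Appendices \ref{app:A} and \ref{app:B}.

\section{Preliminaries}\label{sec:prel}

We write $r_\pm=\max\{\pm r,0\}$, $\nu=(\nu',\nu_3)$, $e_\theta=(\cos\theta,\sin\theta,0)$ and $e_\theta^\perp=\partial_\theta e_\theta$. The open ball of radius $r$ about the origin is $B_r$. We omit the measure in volume and surface integrals. The support function of a convex body $C$ is $h_C$. For convex bodies we refer to \cite{Sc}, and for sets of finite perimeter to \cite{Ma}.

\subsection{Wulff shapes and anisotropic curvatures}

Let $W$ be a convex body and $\phi=h_W$. The perimeter $P_W(E)=\int_{\partial^*E}\phi(\nu)$ does not change if $W$ is translated. We call $W$ \emph{regular} if $\partial W$ is smooth with positive curvature. In this case
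\[
z=z(\nu)=\nabla\phi(\nu)\in\partial W,\qquad s=s(\nu)=z\cdot e_3
\]
denote the point of $\partial W$ with normal $\nu$ and its height. We set $b=\phi(e_3)$.

On an oriented surface, $A=dz=D^2\phi(\nu)\,d\nu$ is an endomorphism of the tangent plane. It has real eigenvalues $\kappa_1\le\kappa_2$, and $H=\tr A$ is the anisotropic mean curvature. For a $1$-homogeneous function $h$ we set $M_h=D^2h\,(D^2\phi)^{-1}$ on $\nu^\perp$. Both $A$ and $M_h$ are self-adjoint for the scalar product $(D^2\phi)^{-1}$, and inequalities between such operators refer to this product.

Let $w(\theta,s)$ be the support function of the section of $W$ at height $s$. Away from its highest and lowest points, $\partial W$ is parametrized by
\[
z(\theta,s)=w\,e_\theta+w_\theta\,e_\theta^\perp+s\,e_3,
\]
with normal parallel to $e_\theta-w_se_3$. The functions $R=w+w_{\theta\theta}$ and $\alpha=-w_{ss}$ are positive, and
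\begin{equation}\label{eq:frame}
z_\theta=R\,e_\theta^\perp,\qquad z_s=w_se_\theta+w_{s\theta}e_\theta^\perp+e_3,\qquad z_{ss}=-\alpha e_\theta-\alpha_\theta e_\theta^\perp .
\end{equation}
Near the top, $R=\sqrt{b-s}\,\tilde R(\theta,\sqrt{b-s})$ with $\tilde R$ smooth and positive. In particular $R_s<0$ there.

\subsection{A family of convex bodies}

Let $W$ be regular with $\min_Ws\le0<b$. For $0<c\le b$ let $\phi_c$ be the support function of $(W\cap\{s\ge c\})-ce_3$, and put $\phi_0=\phi$. Then $\phi_c\le\phi-c\nu_3$, and for $c>0$
\[
\phi_c=\phi-c\nu_3\ \text{ if } s\ge c,\qquad \phi_c=|\nu'|\,w(\theta,c)\ \text{ if } s\le c .
\]
Let $\tau\in C^{1,1}([0,b])$ be convex and non-decreasing, extended affinely to $s<0$. We define the support function
\begin{equation}\label{eq:htau}
h_\tau=\tau(0)\nu_3+\tau'(0)\phi+\int_0^b\phi_c\,\tau''(c)\,dc .
\end{equation}
Differentiating, one finds
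\begin{equation}\label{eq:htau2}
\partial_3h_\tau=\tau(s),\qquad M_{h_\tau}\ge\tau'(s)I,\qquad
\nabla h_\tau\cdot e_\theta=\tau'(s)w(\theta,s)+\int_{s_+}^bw(\theta,c)\tau''(c)\,dc .
\end{equation}

We say that a convex body $C$ has \emph{inner radius $r$} at a point $x\in\partial C$ with normal $\nu$ if
\[
h_C(n)\ge x\cdot n+r\big(\phi(n)-z(\nu)\cdot n\big)-o(|n-\nu|^2)\qquad\text{as } n\to\nu .
\]
Equivalently, for every $r'<r$ the body $x+r'(W-z(\nu))$ lies in $C$ near $x$. Inner radii add under Minkowski sums. The body defined by \eqref{eq:htau} has inner radius $\tau'(s)$.

\subsection{Existence and regularity of minimizers}\label{sec:ex}

We have $\int_{\partial^*E\cap\HH}\nu=\cH^2(\partial^*E\cap\Pi)\,e_3$. After translating $W$, we may therefore assume in \eqref{eq:Pb} that $\omega=0$, $0\in W$ and $b>0$. We call such bodies \emph{admissible}, and we set
\[
\cE_W(E)=\int_{\partial^*E\cap\HH}\phi(\nu)+\int_Et,\qquad W_+=W\cap\{s\ge0\}.
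\]
If $W_+$ contains a ball of radius $r_0$, then
\begin{equation}\label{eq:coer}
\cE_W(E)\ge\cE_{W_+}(E)=P_{W_+}(E)+\int_Et\ge r_0\cH^2(\partial^*E)+\int_Et .
\end{equation}

A small error in the volume can be corrected by a vertical dilation. Hence a minimizer satisfies $\cE_W(E)\le\cE_W(F)+\Lambda\big||F|-V\big|$ for all $F\subset\HH$. Removing a ball and using \eqref{eq:coer} gives the usual density estimate
\begin{equation}\label{eq:dens}
|E\cap(x+B_r)|\ge c\,r^3\qquad\text{for $x$ in the support of $E$ and } r\le r_1 .
\end{equation}
Adding a ball gives the same estimate for the complement, on balls contained in $\HH$. The constants are uniform along a sequence of admissible bodies with admissible limit. Similar estimates hold for minimizers in an $L^1$ neighbourhood of fixed size. For such sets, $L^1$ convergence implies Hausdorff convergence of the supports.

All this also holds if $\R^2$ is replaced by a flat torus, with constants independent of its side when the side is large. By \eqref{eq:dens}, a minimizer consists of a bounded number of separated pieces of bounded diameter. These can be translated horizontally at no cost. So, for a large torus, the two problems have the same minimum value, and a non-convex minimizer in $\HH$ gives a non-convex minimizer over the torus. We fix such a torus whenever we speak of minimizers. Minimizers then exist and form a compact subset of $L^1$, and we regard each of them as a bounded subset of $\HH$.

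\begin{theorem}[{\cite{SSA}, \cite{DM1}, \cite[Theorem 1.5]{DM2}}]\label{th:reg}
Let $W$ be regular with $0\in\inte W$, and let $U$ be $\HH$ or $\R^3$. Assume that $E\subset U$ satisfies
\[
\int_{\partial^*E\cap U}\phi(\nu)\le\int_{\partial^*F\cap U}\phi(\nu)+\Lambda|E\triangle F|
\]
whenever $F\subset U$ and $E\triangle F$ has sufficiently small diameter. Then, up to modifying $E$ on a null set, $\overline{\partial E\cap U}$ is a $C^1$ surface with boundary in $\partial U$. Moreover $s(\nu)=0$ at each of its points on $\partial U$.
\end{theorem}

By elliptic regularity, the surface is $C^2$ for minimizers with a Lipschitz potential. It is smooth up to the boundary for the potential $t$.

\section{A general convexity result for stable equilibria}\label{sec:stable}

In this section $W$ is regular and $0\in\inte W$. We consider bounded open sets $E\subset\HH$ such that $\Sigma=\overline{\partial E\cap\HH}$ is a smooth embedded surface with $\partial\Sigma=\Sigma\cap\Pi$, and such that
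\begin{equation}\label{eq:EL}
\begin{cases}
H=p:=\lambda-t&\text{on }\Sigma,\\
s=0&\text{on }\partial\Sigma,
\end{cases}
\end{equation}
for some $\lambda\in\R$. These are the critical points of $\cE_W-\lambda|\cdot|$. The boundary condition makes $\Sigma$ transversal to $\Pi$.

The second variation of this functional, in terms of the normal velocity, is $-\cB(f,f)$, where
\[
\cB(\psi,f)=\int_\Sigma\Big[\big(\tr(A\,d\nu)-\nu_3\big)\psi f-D^2\phi(\nu)\nabla\psi\cdot\nabla f\Big]+\int_{\partial\Sigma}q\,\psi f
\]
and $q$ is a smooth function. This is the formula of \cite{GX}, with the term $-\nu_3$ coming from gravity. We do not need the value of $q$. We only use that the natural boundary condition of $\cB$ is the linearization of $s=0$. In other words, if a deformation with velocity $Y$ keeps $\partial\Sigma$ in $\Pi$ and keeps $s=0$ there, then
\begin{equation}\label{eq:lin}
\cB(\psi,Y\cdot\nu)=-\int_\Sigma\psi\,\delta_Y(H+t)\qquad\text{for all }\psi\in H^1(\Sigma).
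\end{equation}

\begin{defin}
A set $E$ as above is a \emph{stable equilibrium} if \eqref{eq:EL} holds and $\cB(f,f)\le0$ for every $f\in H^1(\Sigma)$ with $\int_\Sigma f=0$.
\end{defin}

\begin{theorem}\label{th:stable}
Every stable equilibrium is convex. Moreover,
\begin{equation}\label{eq:nolift}
s\ge\tfrac12\big(\lambda t-\tfrac12t^2\big)\ge\tfrac14t^2\qquad\text{on }\Sigma .
\end{equation}
\end{theorem}

\begin{remark}\label{rem:loc}
By Theorem \ref{th:reg}, this applies to every volume-constrained $L^1$-local minimizer of $\cE_W$.
\end{remark}

\begin{remark}
The lower bound $t^2/4$ does not depend on $W$. It will therefore survive the passage to non-smooth tensions.
\end{remark}

Let $E$ be a stable equilibrium and let $E_0=\partial E\cap\Pi$ be its base, with area $|E_0|$. We set
\[
V=|E|,\qquad G=\int_Et,\qquad P=\int_\Sigma\phi(\nu).
\]
We shall use repeatedly that $\int_\Sigma\chi(t)\nu_3=\chi(0)|E_0|+\int_E\chi'(t)$.

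\begin{lemma}\label{lem:id}
One has $p\ge0$ on $\Sigma$, and
\begin{equation}\label{eq:id}
2P=3\lambda V-4G,\qquad \lambda|E_0|\ge V,\qquad \lambda^2\ge2b .
\end{equation}
\end{lemma}

\begin{proof}
At a highest point $H\ge0$, so $p\ge0$ on $\Sigma$. The first formula is stationarity under dilations. Since $d(z_1dx_2-z_2dx_1)=H\,dx_1\wedge dx_2$ on $\Sigma$, Stokes' theorem gives
\[
\lambda|E_0|-V=\int_\Sigma p\,\nu_3=\int_{\partial\Sigma}w(\theta,0)\ge0 .
\]

Suppose that $\lambda^2<2b$. Choose $\beta>0$ so small that $\varsigma(t)=(1+\beta)(\lambda t-t^2/2)+\beta<b$ on $[0,\lambda]$. Fix $\theta$, let $k'(t)=w_s(\theta,\varsigma(t))$, and maximize $x\cdot e_\theta-k(t)$ on $\overline E$.

The maximum is not attained on $\Pi$. At such a point, $z_s(\theta,0)$ would point into $\Sigma$, and the derivative along it would be $w_s(\theta,0)-w_s(\theta,\beta)>0$. Hence $\Sigma$ touches a cylinder $\{x\cdot e_\theta=k(t)+\text{const}\}$ from inside at an interior point. The cylinder has anisotropic mean curvature $\varsigma'=(1+\beta)p$, so $p\ge(1+\beta)p$ there. But the normal at this point is not vertical, so the point is not a highest one and $p>0$. This is a contradiction.
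\end{proof}

\begin{lemma}\label{lem:nodal}
The surface $\Sigma$ is connected. For every $\theta$, the sets $\{\nu\cdot e_\theta>0\}$ and $\{\nu\cdot e_\theta<0\}$ are connected.
\end{lemma}

\begin{proof}
Let $u=\nu\cdot e_\theta$. By \eqref{eq:lin}, $\cB(\cdot,u)=0$. On each component of $\Sigma$ the function $u$ has zero mean and is not identically zero, so it changes sign. It is thus enough to exclude three nodal domains $D_1,D_2,D_3$. We may take $D_1$ and $D_3$ in the same component.

Choose $c$ so that $f=u1_{D_1}-cu1_{D_2}$ has zero mean. Then $\cB(f,f)=0$, and stability gives $\cB(\psi,f)=\kappa\int_\Sigma\psi$ for all $\psi$ and some constant $\kappa$. Testing in $D_3$ shows that $\kappa=0$. So $f$ solves a linear elliptic equation and vanishes on $D_3$ but not on $D_1$. This contradicts unique continuation.
\end{proof}

\begin{lemma}\label{lem:test}
One has $\cB(x\cdot\nu,x\cdot\nu)=3\lambda V-8G$. If $\tau(0)=0$ in \eqref{eq:htau} and $\psi\ge0$ is Lipschitz, then
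\begin{equation}\label{eq:test}
\cB\big(\psi,h_\tau(\nu)-x\cdot\nu\big)\ge\int_\Sigma\psi\,\big[\tau'(s)(p^2-2\det A)-2p+\lambda-\tau(s)\big].
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ be smooth and $1$-homogeneous, with $\partial_3h(\nu)=0$ on $\partial\Sigma$. The deformation $x+\epsilon(\nabla h(\nu)-x)$ keeps $\partial\Sigma$ in $\Pi$. Its differential is $I+\epsilon(M_hA-I)$, so it does not change the normal. By \eqref{eq:lin},
\[
\cB\big(\psi,h(\nu)-x\cdot\nu\big)=\int_\Sigma\psi\,\big[\tr(M_hA^2)-2p+\lambda-\partial_3h(\nu)\big].
\]
The choice $h=0$ gives the first claim. Since $\tr A^2=p^2-2\det A$, the second claim follows from \eqref{eq:htau2} once $h_\tau$ has been smoothed.

To smooth it, first approximate $\tau''$ by non-negative functions in $C_c^\infty(0,b)$. Then $h_\tau$ is smooth except at $-e_3$. Near that point it equals $\tau'(0)\phi+h_D(\nu')$, with $D$ a smooth planar convex body or a point. Up to a horizontal linear term, $h_D$ is positive or zero. Replace it by $|\nu_3|\,\zeta(h_D(\nu')/|\nu_3|)$, where $\zeta$ is smooth, convex, constant near $0$ and equal to the identity beyond $\epsilon$. This keeps the bound on $M_h$ and changes $\partial_3h$ by $O(\epsilon)$. The approximations converge uniformly with bounded Lipschitz constants, so \eqref{eq:test} passes to the limit.
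\end{proof}

\subsection{Absence of handles}

\begin{proposition}\label{prop:genus}
The surface $\partial E=\Sigma\cup E_0$ is a topological sphere.
\end{proposition}

\begin{proof}
Assume that it is not. A shear $(x',t)\mapsto(x'-t\beta,t)$, applied to both $E$ and $W$, preserves the problem. So does the scaling $E\mapsto\kappa E$, $W\mapsto\kappa^2W$. We may thus assume that the highest point of $W$ is $\frac12e_3$. Then
\begin{equation}\label{eq:norm}
\phi\ge\tfrac12(\nu_3)_+,\qquad\phi_c\ge0,\qquad\eps:=\lambda-1\ge0 .
\end{equation}

\smallskip
\textbf{Step 1.} The sign of the curvature term.

The Gauss map sends $\partial\Sigma$ into the curve $\{s=0\}$. It therefore has degrees $d_+$ over $\{s>0\}$ and $d_-$ over $\{s<0\}$. The Poincar\'e--Hopf theorem, applied to the tangential part of a generic vector near $e_3$, gives $d_++d_-=\chi(\Sigma)$. The difference $d_+-d_-$ is the total turning number of $\partial E_0$, which is $\chi(E_0)$.

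Let $N$ be the number of components of $\partial\Sigma$. Then $\chi(\Sigma)\le2-N\le\chi(E_0)$, because $\Sigma$ is connected. Hence
\[
2d_+=\chi(\partial E)\le0,\qquad 2d_-=\chi(\Sigma)-\chi(E_0)\le0 .
\]
It follows that $\int_\Sigma\psi(\nu)\det A\le0$ for every $\psi\ge0$. So the term $\det A$ can be dropped from \eqref{eq:test} whenever $\psi$ depends only on $\nu$.

\smallskip
\textbf{Step 2.} The quantity $X=2\lambda P/V$ is at most $3$.

Let $r=3V/P$, so that $f=r\phi(\nu)-x\cdot\nu$ has zero mean. We use \eqref{eq:test} with $\psi=\phi(\nu)$ and $\tau(s)=\rho s$, and integrate over $\rho\in(0,r)$. By \eqref{eq:id} and $s\le\frac12$,
\[
0\ge\cB(f,f)\ge3\lambda V-8G+\int_\Sigma\phi\,\big[(rp-2)^2-4+2r\lambda-r^2s\big]\ge3V\Big(\lambda-\frac r2\Big).
\]
Thus $r\ge2\lambda$, that is, $X\le3$.

\smallskip
\textbf{Step 3.} A second test function.

For $\rho>0$ set
\begin{equation}\label{eq:family}
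c(\rho)=\tfrac12(1-\rho^{-2})_+,\qquad \tau_\rho(0)=0,\qquad\tau_\rho'(s)=\min\{\rho,(1-2s_+)^{-1/2}\}.
\end{equation}
Then $h_{\tau_\sigma}=\int_0^\sigma\phi_{c(\rho)}\,d\rho$. We have $\phi_c\ge|\nu'|w(\theta,c)\ge\kappa|\nu'|\sqrt{1-2c}$ for some $\kappa>0$. Hence $\int_\Sigma h_{\tau_\sigma}(\nu)$ tends to infinity with $\sigma$, and we can fix $\sigma$ with
\[
\int_\Sigma h_{\tau_\sigma}(\nu)=3V .
\]
From $\phi_c\le\phi-c\nu_3$ we get $3V\le\sigma P-|E_0|\int_0^\sigma c(\rho)\,d\rho$. In particular $\sigma\ge r\ge2$, and then $\int_0^\sigma c\ge\sigma/2-1\ge0$. Since $|E_0|\ge V/\lambda$, we obtain $3\lambda-1\le\frac\sigma2(X-1)$. With $Z=X-1$ and $\delta=1/\sigma$, this reads
\begin{equation}\label{eq:delta}
0<Z\le2,\qquad\delta\le\frac Z{2(2+3\eps)} .
\end{equation}

Let $f_\rho=h_{\tau_\rho}(\nu)-x\cdot\nu$. Then $f_\sigma$ has zero mean, and
\[
\cB(f_\sigma,f_\sigma)=\cB(x\cdot\nu,x\cdot\nu)+2\int_0^\sigma\cB\big(\phi_{c(\rho)}(\nu),f_\rho\big)\,d\rho .
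\]
Lemma \ref{lem:test}, Step 1 and \eqref{eq:id} give
\begin{equation}\label{eq:Xi0}
\cB(f_\sigma,f_\sigma)\ge6\eps V-4G+\int_\Sigma\Xi,
\end{equation}
where
\begin{equation}\label{eq:Xi}
\Xi=2\phi+2\int_0^\sigma\phi_{c(\rho)}\,\mu_\rho\,d\rho,\qquad\mu_\rho=\tau_\rho'(s)p^2-2p+1-\tau_\rho(s).
\end{equation}

\smallskip
\textbf{Step 4.} The contradiction.

Lemma \ref{lem:point} states that
\[
\Xi\ge2(1-p)_+^2\nu_3+2\delta p(1-p)_+(\nu_3)_+-\tfrac14\delta^2(\nu_3)_+-\tfrac34\delta^2(\nu_3)_- .
\]
Since $1-p=t-\eps$, the first term has integral $4\int_E(t-\eps)_+\ge4G-4\eps V$. By \eqref{eq:norm},
\[
\int_\Sigma(\nu_3)_-\le\int_\Sigma(\nu_3)_+\le2P=\frac{XV}\lambda .
\]
Stability and \eqref{eq:Xi0} now give
\begin{equation}\label{eq:final}
0\ge2\eps\lambda+\frac{2\delta\lambda}V\int_\Sigma p(1-p)_+(\nu_3)_+-\delta^2X .
\end{equation}

If $\eps\ge\frac15$, then $2\eps\lambda\ge0.48>3/2.6^2\ge\delta^2X$, which contradicts \eqref{eq:final}.

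Let $\eps<\frac15$. For $0\le t\le\lambda$ we have $pt-p(1-p)_+=p\min\{t,\eps\}\le\eps$. Moreover,
\[
\int_\Sigma pt\,(\nu_3)_+\ge\int_\Sigma pt\,\nu_3=\lambda V-2G=\frac V{2\lambda}(X-\lambda^2).
\]
Dividing \eqref{eq:final} by $\delta$, we find
\[
0\ge\frac{2\eps\lambda}\delta+X-\lambda^2-2\eps X-\delta X=\frac{2\eps\lambda}\delta+Z(1-2\eps)-4\eps-\eps^2-\delta X .
\]
By \eqref{eq:delta}, $2\eps\lambda/\delta\ge4\eps+10\eps^2$ and $\delta X\le\frac34Z(1-\eps)$. The right-hand side is therefore at least $Z(1-5\eps)/4>0$, a contradiction.
\end{proof}

\subsection{Convexity}

\begin{proof}[Proof of Theorem \ref{th:stable}]
We call \emph{poles} the points of $\Sigma$ where $\nu=\pm e_3$. Elsewhere $\theta$ denotes the angle of $\nu'$. We set
\[
Q=\lambda t-\tfrac12t^2-s,
\]
so that $Q=0$ on $\partial\Sigma$.

\smallskip
\textbf{Step 1.} For a horizontal unit vector $e$, the function $u=\nu\cdot e$ has no critical zeros on $\Sigma$.

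Let $x_0$ be a critical zero, and use isothermal coordinates for the principal part of the equation $\cB(\cdot,u)=0$. By the Hartman--Wintner theorem \cite{HW}, $u$ is asymptotic at $x_0$ to a non-zero homogeneous harmonic polynomial of degree $k\ge2$. At a boundary point, one first divides $u$ by a positive function to obtain a Neumann condition, and reflects evenly. The polynomial is then a multiple of $r^k\cos k\vartheta$ on the half-plane $0\le\vartheta\le\pi$.

In both cases, after changing the sign of $u$ if necessary, there are three consecutive sectors at $x_0$ with signs $+,-,+$. By Lemma \ref{lem:nodal}, the two positive sectors can be joined inside $\{u>0\}\setminus\partial\Sigma$. This gives a Jordan curve through $x_0$ on the sphere $\partial E$.

The middle sector lies on one side of this curve. The other side also meets $\{u<0\}$. For an interior point, it contains the next sector. For a boundary point, it contains the rest of the component of $\partial\Sigma$ through $x_0$, on which $u$ takes both signs. This contradicts the connectedness of $\{u<0\}$.

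It follows that $d\theta\ne0$ away from the poles, and that $\det A\ne0$ at the poles.

\smallskip
\textbf{Step 2.} The functions $(\theta,Q)$ are global coordinates.

Away from the poles, the tangent plane is spanned by $e_\theta^\perp$ and $z_s$. So for some $1$-form $\varpi$,
\[
dx=\varpi\,e_\theta^\perp+dt\,z_s,\qquad dz=R\,d\theta\,e_\theta^\perp+ds\,z_s .
\]
By \eqref{eq:frame}, the equations $\tr A=p$ and $d(dx)=0$ become
\begin{equation}\label{eq:struct}
\varpi\wedge dQ=R\,d\theta\wedge dt,\qquad\varpi\wedge d\theta=\alpha\,dt\wedge dQ,\qquad d\varpi=R_s\,dt\wedge d\theta+\alpha_\theta\,dt\wedge dQ .
\end{equation}
In the frame dual to $(\varpi,dt)$, the first two equations read $Q_2=R\theta_1$ and $\theta_2=-\alpha Q_1$. Hence
\[
d\theta\wedge dQ=(R\theta_1^2+\theta_2^2/\alpha)\,\varpi\wedge dt\ne0 .
\]

At a pole, $dQ=\nabla t\cdot(pI-A)\,dx$ vanishes. Its Hessian there is
\[
-\nu_3\,d\nu\,(pI-A)=-\nu_3\det A\,(D^2\phi)^{-1},
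\]
which is definite. So all the critical points of $Q$ are non-degenerate interior extrema, and $Q$ is constant on $\partial\Sigma\ne\emptyset$. Since $\Sigma$ is connected, Morse theory shows that it is a disc with a single pole.

This pole is the highest point of $\Sigma$, and $Q$ attains there its maximum $Q_T>0$. The angle $\theta$ has degree one on the level curves near the pole, hence on all of them. Thus $(\theta,Q)$ is a diffeomorphism from $\Sigma$ minus the pole onto $\mathbb S^1\times[0,Q_T)$.

In these coordinates \eqref{eq:struct} gives $\varpi=Rt_Q\,d\theta-\alpha t_\theta\,dQ$ and
\[
(Rt_Q)_Q+(\alpha t_\theta)_\theta-R_st_Q+\alpha_\theta t_\theta=0 .
\]
Here and below, $R$, $\alpha$ and their partial derivatives are evaluated at $(\theta,s(\theta,Q))$. We have $pt_Q=1+s_Q$, $pt_\theta=s_\theta$ and $p^2=\lambda^2-2(s+Q)>0$. Therefore
\begin{equation}\label{eq:s}
Rs_{QQ}+\alpha s_{\theta\theta}+R_s(s_Q^2-1)+(2\alpha_\theta+\alpha_ss_\theta)s_\theta+\frac{R(1+s_Q)^2+\alpha s_\theta^2}{\lambda^2-2(s+Q)}=0 .
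\end{equation}
The last numerator is positive, because $dt\ne0$.

\smallskip
\textbf{Step 3.} Proof of \eqref{eq:nolift}.

The normal $-e_3$ is not attained and $R_s<0$ near the top. So $R_s/R$ is bounded from above on $\Sigma$. Let $\beta<1$ be so close to $1$ that $(1-\beta^2)R_s/R<\lambda^{-2}$, and put $v=s-\beta Q$.

At an interior minimum of $v$ other than the pole, we would have $s_Q=\beta$ and $s_\theta=0$. The left-hand side of \eqref{eq:s} would then be positive. At the pole, the Hessian of $v$ is $-d\nu\,((1+\beta)A-\beta pI)$. It is negative on the eigenvector of $\kappa_2\ge p/2$, so the pole is not a minimum either. Hence $v\ge0$. Letting $\beta\to1$ gives $s\ge Q$, which is the first inequality in \eqref{eq:nolift}. The second follows from $t\le\lambda$.

\smallskip
\textbf{Step 4.} The function $s$ is strictly increasing in $Q$.

The function $s$ is continuous on $\mathbb S^1\times[0,Q_T]$. It equals $0$ at $Q=0$, equals $b$ at $Q=Q_T$, and lies strictly in between elsewhere. Let $\Delta$ be the maximum of $Q'-Q$ over all $(\theta,Q,Q')$ with $s(\theta,Q')\le s(\theta,Q)$.

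Suppose that $\Delta>0$. At a maximizing triple we have $0<Q<Q'<Q_T$. The function $s(\cdot,\cdot+\Delta)-s$ is non-negative near $(\theta,Q)$ and vanishes there. Now subtract \eqref{eq:s} at $(\theta,Q)$ from \eqref{eq:s} at $(\theta,Q')$. The values and first derivatives of $s$ agree. The second-order terms give a non-negative contribution, and the last term gives a positive one. This is impossible, so $\Delta=0$.

\smallskip
\textbf{Step 5.} Conclusion.

By Step 4 the Gauss map is injective. Let $x\in\Sigma\setminus\partial\Sigma$, so that $s(x)>0$. As in the proof of Lemma \ref{lem:id}, the maximum of $y\mapsto y\cdot\nu(x)$ on $\overline E$ is not attained on $\Pi$. It is attained at a point with normal $\nu(x)$, hence at $x$. So the connected open set $E$ has a supporting plane at every boundary point, and it is convex.
\end{proof}

\section{An application to arbitrary surface tensions}\label{sec:general}

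We now return to \eqref{eq:Pb}, with no regularity assumption on $\phi$.

\begin{theorem}\label{th:main}
Let $\phi\colon\R^3\to\R$ be convex, positively $1$-homogeneous and positive away from the origin. Let $-\phi(e_3)<\omega\le\phi(-e_3)$ and $V>0$. Then \eqref{eq:Pb} has a minimizer, and every minimizer agrees with a convex body up to a null set.
\end{theorem}

\begin{remark}
The proof also shows that every minimizer of $\cE_W$ minimizes $\cE_{W_+}$. So the minimal energy depends only on the Winterbottom shape $W_+$, as it does without gravity.
\end{remark}

The main point is the following separation property.

\begin{proposition}\label{prop:gap}
Let $W$ be admissible with $W=W_+$. A convex minimizer of $\cE_W$ is not an $L^1$ limit of non-convex minimizers.
\end{proposition}

\begin{proof}
Suppose that non-convex minimizers $E_j$, identified with their supports, converge to a convex minimizer $K$. Then $P_W(E_j)\to P_W(K)$. We write $\hat F$ for the convex hull of $F$. Each set $\hat E_j\setminus E_j$ contains a ball, whose radius we call $2r_j$. We put $\delta_j=r_j/j$.

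\smallskip
\textbf{Step 1.} Smooth approximation.

We select $E_j$ by a penalization, as in \cite{DM2}. Fix $j$ and let $\psi=\min\{1,\operatorname{dist}(\cdot,E_j)\}$. Take regular bodies $W^k\to W$ with $\min_{W^k}s=0$. Minimize
\[
P_{W^k}(F)+\int_F\big(t+kt_-+\tfrac12\delta_j\psi\big)
\]
among sets of volume $V$, no longer confined to $\{t>0\}$. The set $E_j$ is the only minimizer of $\cE_W+\frac12\delta_j\int\psi$. So, as $k\to\infty$, the minimizers converge to $E_j$ and their perimeters converge to $P_W(E_j)$.

The estimates of Section \ref{sec:ex} hold for these sets uniformly in $j$ and $k$, and their Lagrange multipliers are bounded by $\Lambda$. By Theorem \ref{th:reg}, their boundaries are closed $C^2$ surfaces.

Choose $k=k(j)$ large, and let $\lambda_j$ be the multiplier plus $\delta_j/2$. We obtain regular bodies $W_j\to W$ and compact $C^2$ sets $F_j\subset\{t\ge-\delta_j\}$ with the following properties.
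\begin{enumerate}
\item[(a)] $F_j\to K$ in $L^1$ and in the Hausdorff distance, and $P_{W_j}(F_j)\to P_W(K)$. Every compact subset of $\inte K$ lies in $F_j$ for large $j$.
\item[(b)] $\hat F_j\setminus F_j$ contains a ball of radius $r_j$.
\item[(c)] With $p=\lambda_j-t$, one has $H<p$ on $\partial F_j$ and $H\ge p-\delta_j$ on $\partial F_j\cap\HH$.
\end{enumerate}
Looking at a highest point, we see that $p>0$ on $F_j$.

We now drop the index $j$ from $F_j$ and $\delta_j$. The symbols $\phi$, $z$, $A$ and $M_h$ refer to $W_j$. Lemma \ref{lem:body} applies with a constant $d$ independent of $j$. It gives $\eps>0$, also independent of $j$, and a convex body $C$ such that
\begin{equation}\label{eq:C}
C+B_{4\eps}\subset\hat F,\qquad C\text{ has inner radius }\frac1{p(y)-2\eps}\le\frac1{2\eps}\text{ at each }y\in\partial C .
\end{equation}
It also shows that $\hat F$ has inner radius $1/p$ at each boundary point.

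\smallskip
\textbf{Step 2.} A convex body touching $\partial F$ from inside.

Let $C^\sigma=(1-\sigma)\hat F+\sigma C$. For $\sigma'<\sigma$ we have
\begin{equation}\label{eq:nest}
C^\sigma+(\sigma-\sigma')B_{4\eps}\subset C^{\sigma'}\subset C^\sigma+(\sigma-\sigma')\overline B_d .
\end{equation}
Let $\sigma_0$ be the least value with $C^{\sigma_0}\subset F$. By (a), $\sigma_0\to0$ as $j\to\infty$. By (b), $\sigma_0\ge r_j/d$, so $\sigma_0\eps>\delta$ for large $j$. Fix $\sigma$ by $\sigma-\sigma_0=\sigma\eps/(4d)$, and consider the open set
\[
\{a\in B_\eps:\ C^\sigma+\sigma a\subset\inte F\}.
\]
By \eqref{eq:nest}, it contains $B_{\eps^2/d}$ and omits a point of $\overline B_{\eps/4}$. Let $U$ be its component containing the origin, and let $\Gamma=\partial U\cap B_\eps$.

For $a\in\Gamma$, the body $C^\sigma+\sigma a$ touches $\partial F$ from inside at a point
\begin{equation}\label{eq:touch}
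x=(1-\sigma)\hat x+\sigma(y+a).
\end{equation}
Here $\hat x\in\partial\hat F$ and $y\in\partial C$ have the same normal $\nu$ as $x$. Since $x+\sigma B_{3\eps}\subset\hat F$, the point $x$ lies in $\HH$. By the convexity of $r\mapsto1/r$, the touching body has at $x$ the inner radius
\begin{equation}\label{eq:rad}
\frac{1-\sigma}{p(\hat x)}+\frac\sigma{p(y)-2\eps}\ge\frac1{p(x)-\sigma\eps}\ge\frac1{H(x)} .
\end{equation}
So $\partial F$ has $\kappa_2\le p-\sigma\eps$ at $x$. By (c), $\kappa_1\ge\sigma\eps-\delta>0$. In particular, $x$ is not interior to any segment contained in $F$.

We claim that $U$ is convex. Otherwise, since $U$ is open and connected, there is a segment in $\overline U$ with endpoints in $U$ and an interior point $a\in\Gamma$. The corresponding point $x$ would be interior to a segment contained in $F$, which we have just excluded.

Thus $U$ lies in a half-space $\{a\cdot n\le\eps/4\}$ with $|n|=1$. The rays from $B_{\eps^2/d}$ in the direction $n$ leave $U$ inside $B_\eps$. Therefore
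\begin{equation}\label{eq:Gamma}
\cH^2(\Gamma)\ge\pi\eps^4/d^2 .
\end{equation}
We set $C'=C^\sigma+\sigma\overline U$. This is a convex body contained in $F$.

\smallskip
\textbf{Step 3.} There are many touching normals.

Let $N\subset\mathbb S^2$ be the set of normals at the points \eqref{eq:touch}. We prove that
\begin{equation}\label{eq:many}
\cH^2(z(N))\ge c_0:=4\pi\eps^6/d^2 .
\end{equation}
At $\nu\in N$, the function
\[
h_{C'}=(1-\sigma)h_{\hat F}+\sigma h_C+\sigma h_U
\]
is touched from above by the $C^2$ support function of the strictly convex piece of $\partial F$ near $x$. Hence each of the three convex summands has a quadratic upper bound at $\nu$. So $\hat x=\nabla h_{\hat F}(\nu)$ is an exposed point and lies on $\partial F$. Also $a=\nabla h_U(\nu)$, and $\nabla h_U$ is pointwise Lipschitz on $N$. The area formula gives
\begin{equation}\label{eq:area}
\cH^2(\Gamma)\le\int_N\det M_{h_U}\,\det D^2\phi .
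\end{equation}

At almost every $\nu\in N$ the three summands are twice differentiable. Put $r=1/H(x)$ and $\hat r=1/p(\hat x)$. Comparing Hessians and using \eqref{eq:rad}, we get
\[
A(x)^{-1}-rI\ge(1-\sigma)(M_{h_{\hat F}}-\hat rI)+\sigma M_{h_U}.
\]
For an invertible $2\times2$ matrix $M$ one has
\[
\det(M-\rho I)=\rho^2+(1-\rho\tr M^{-1})\det M .
\]
Thus $\det(A(x)^{-1}-rI)=r^2$. Since $F\subset\hat F$, we have $\tr M_{h_{\hat F}}^{-1}\le H(\hat x)\le1/\hat r$. So $M_{h_{\hat F}}-\hat rI$ is positive, with determinant at least $\hat r^2$. Minkowski's determinant inequality, \eqref{eq:rad} and \eqref{eq:C} give
\[
\sigma\sqrt{\det M_{h_U}}\le r-(1-\sigma)\hat r\le\frac\sigma{2\eps}.
\]
Together with \eqref{eq:Gamma} and \eqref{eq:area}, this proves \eqref{eq:many}.

\smallskip
\textbf{Step 4.} A calibration between $C'$ and $\hat F$.

Let $m=h_{\hat F}-h_C-h_U$, so that $m\ge\eps$ on $\mathbb S^2$. The boundaries of the convex bodies with support functions $h_{\hat F}-\rho m$, $0\le\rho\le\sigma$, foliate $\hat F\setminus\inte C'$. For large $j$ each of these bodies has $W_j/(2d)$ as a Minkowski summand. So each leaf has a unique normal $n$ at every point.

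The field $n$ is Lipschitz. Indeed, take points $x_1,x_2$ on the leaves $\rho_1,\rho_2$, with normals $n_1,n_2$. Adding the two inner ball conditions gives, for some $\kappa>0$ depending on $j$,
\[
\kappa|n_1-n_2|^2\le(x_1-x_2)\cdot(n_1-n_2)+(\rho_1-\rho_2)\big(m(n_1)-m(n_2)\big),
\]
and $|\rho_1-\rho_2|\le|x_1-x_2|/\eps$.

The divergence of $\zeta=z(n)$ is the anisotropic mean curvature of the leaves, so it is non-negative. The divergence theorem on $F\setminus C'$ gives
\begin{equation}\label{eq:exc}
\mathcal X_j:=\int_{\partial F}\big(\phi(\nu_F)-\zeta\cdot\nu_F\big)\le P_{W_j}(F)-P_{W_j}(C')\longrightarrow0 .
\end{equation}
Here we used (a) and $C'\to K$. The integrand is non-negative.

\smallskip
\textbf{Step 5.} The contradiction.

Let $\nu\in N$, with $x$ and $\hat x$ as in \eqref{eq:touch}. The segment from $x$ to $\hat x$ has direction $v=\hat x-y-a$, where $v\cdot\nu\ge\eps$ and $|v|\le d$. Along this segment $n=\nu$.

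Both endpoints lie on $\partial F$ with normal $\nu$. So the segment starts outside $F$ and ends inside $F$. At the first point $x^*$ where it enters $F$, we have $\nu_F\cdot v\le0$. Therefore
\begin{equation}\label{eq:back}
\zeta(x^*)=z(\nu),\qquad|\nu_F(x^*)-\nu|\ge\eps/d .
\end{equation}
If the support functions are twice differentiable at $\nu$, then $\zeta$ is differentiable at $x^*$. Its differential kills $v$ and has eigenvalues in $[0,2d]$ on $\nu^\perp$. So its Jacobian on any plane is at most $4d^3/\eps$.

Put $\gamma_j=\sqrt{\mathcal X_j}+1/j$. Let $S_j$ be the set of points $z(\nu)\in\partial W_j$ for which some unit vector $n$ satisfies
\[
|n-\nu|\ge\eps/d\qquad\text{and}\qquad\phi(n)-z(\nu)\cdot n\le\gamma_j .
\]
Every limit of points of $S_j$ is a point of $\partial W$ having two normals at distance at least $\eps/d$. Such points form a compact $\cH^2$-null set. The area measures of $\partial W_j$ converge weakly to that of $\partial W$, so $\cH^2(S_j)\to0$.

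By \eqref{eq:many}, the set $z(N)\setminus S_j$ has area at least $c_0/2$ for large $j$. By the area formula, the corresponding points $x^*$ cover an area at least $c_0\eps/(8d^3)$ on $\partial F$. By \eqref{eq:back}, the integrand in \eqref{eq:exc} exceeds $\gamma_j$ at these points. Hence
\[
\frac{c_0\eps}{8d^3}\,\gamma_j\le\mathcal X_j\le\gamma_j^2 .
\]
This is impossible, because $0<\gamma_j\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We normalize $W$ as in Section \ref{sec:ex}, where existence was shown. Take regular bodies $W_k\to W_+$ with $0\in\inte W_k$. By \eqref{eq:coer}, $\cE_{W_k}\to\cE_{W_+}$ uniformly on sets of bounded energy.

\smallskip
\textbf{Step 1.} The minimizers of $\cE_{W_+}$ are convex.

Let $\mathcal M_0$ and $\mathcal M_1$ be the sets of convex and of non-convex minimizers. The set $\mathcal M_0$ is compact. By Proposition \ref{prop:gap}, so is $\mathcal M_1$.

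Suppose that $\mathcal M_1\ne\emptyset$, and choose a closed $\rho$-neighbourhood of it in $L^1$ that is disjoint from $\mathcal M_0$. Let $E_k$ minimize $\cE_{W_k}$ among the sets of volume $V$ in this neighbourhood. A subsequence converges to a minimizer of $\cE_{W_+}$, which must lie in $\mathcal M_1$. So $E_k$ is eventually a local minimizer, and it is convex by Remark \ref{rem:loc}. Then its limit is convex, a contradiction.

\smallskip
\textbf{Step 2.} The minima of $\cE_W$ and $\cE_{W_+}$ agree.

Let $K_k$ minimize $\cE_{W_k}$. These sets are convex and satisfy \eqref{eq:nolift}. A subsequence converges to a convex minimizer $K$ of $\cE_{W_+}$.

Let $x\in\partial K\cap\HH$ have a unique normal $\nu$, and take $x_k\in\partial K_k$ with $x_k\to x$. The normals at $x_k$ converge to $\nu$. The corresponding points of $\partial W_k$ accumulate at some $z\in W_+$ with
\[
z\cdot\nu=h_{W_+}(\nu),\qquad z\cdot e_3\ge t^2/4>0 .
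\]
So $z$ is a local maximum of $y\mapsto y\cdot\nu$ on $W$, hence a global one. Thus $h_W(\nu)=h_{W_+}(\nu)$ almost everywhere on $\partial K\cap\HH$, and $\cE_W(K)=\cE_{W_+}(K)$.

Since $\cE_W\ge\cE_{W_+}$, every minimizer of $\cE_W$ minimizes $\cE_{W_+}$. It is convex by Step 1.
\end{proof}

\appendix

\section{A pointwise inequality}\label{app:A}

This appendix contains the estimate used in Proposition \ref{prop:genus}.

\begin{lemma}\label{lem:point}
Let $W$ be regular, with $0\in\inte W$ and highest point $\frac12e_3$. Let $\sigma=1/\delta\ge2$. For every $p\ge0$ and $\nu\in\mathbb S^2$, the quantity defined by \eqref{eq:family} and \eqref{eq:Xi} satisfies
\[
\Xi\ge2(1-p)_+^2\nu_3+\big(2\delta p(1-p)_+-\tfrac14\delta^2\big)(\nu_3)_+-\tfrac34\delta^2(\nu_3)_- .
\]
\end{lemma}

\begin{proof}
For $\rho\le1$ we have $\mu_\rho=\rho(p^2-s)-2p+1$. If $s\le0$, then $\mu_\rho=(p-1)^2-s\ge0$ for $\rho\ge1$. Hence
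\[
\Xi\ge(p-2)^2\phi\ge2\big(1-p+\tfrac p2\big)^2(\nu_3)_+,
\]
and the claim follows.

Let $s>0$, and put
\[
a=\max\{\delta,\sqrt{1-2s}\},\quad y=\frac pa,\quad m=\frac{1-a^2}2,\quad\ell=-\log a,\quad g=m-a^2\ell,\quad\vartheta=\frac{s-m}{a^2}.
\]
Then $0\le\vartheta\le\frac12$, and $\vartheta=0$ unless $a=\delta$. As functions of $m$,
\begin{equation}\label{eq:series}
\ell=m+m^2+\tfrac43m^3+\cdots,\qquad g=m^2+\tfrac23m^3+\tfrac23m^4+\cdots,
\end{equation}
and all the coefficients are positive.

For $1\le\rho\le1/a$ we have $\phi_{c(\rho)}=\phi-c(\rho)\nu_3$ and
\[
\mu_\rho=\rho\big(p^2+\tfrac12-s\big)-2p+\frac1{2\rho}.
\]
For $1/a<\rho\le\sigma$ we have $\mu_\rho=a(y-1)^2$. Integration gives
\begin{equation}\label{eq:split}
\Xi=J\phi-D\nu_3+2a(y-1)^2\int_{1/a}^\sigma\phi_{c(\rho)}\,d\rho,
\end{equation}
where
\[
J=(y-2)^2+\ell-\vartheta,\qquad D=2\int_1^{1/a}c(\rho)\mu_\rho\,d\rho=gy^2-2(1-a)^2y+m\ell-\vartheta g .
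\]
Note that $J\ge0$, since $\ell\ge\log2>\frac12$ when $\vartheta>0$.

\smallskip
\textbf{Step 1.} The case $\nu_3\ge0$.

Here $\phi\ge\nu_3/2$, so $\Xi\ge(J/2-D)\nu_3$. We compute
\[
\frac J2-D=\big(\tfrac12+\ell\big)p^2-2(2-a)p+2+\frac{a^2\ell}2-\vartheta a^2\big(\tfrac12+\ell\big).
\]
The last two terms add up to at least $-\delta^2/4$. Also $\frac12+\ell\ge\frac12(2-a)^2$. Hence
\[
\frac J2-D\ge2\Big(1-p+\frac{ap}2\Big)^2-\frac{\delta^2}4 .
\]
Since $a\ge\delta$, this gives the claim.

\smallskip
\textbf{Step 2.} The case $\nu_3<0$.

We have $z\cdot(\nu',0)=\phi-s\nu_3\ge s|\nu_3|$. The segment from $z$ to $\frac12e_3$ lies in $W$. So, when $a>\delta$,
\[
\phi_{c(\rho)}\ge\frac{m|\nu_3|}{a^2\rho^2}\qquad\text{for }\rho\ge1/a .
\]
With $\kappa=2(1-\delta/a)$, formula \eqref{eq:split} gives $\Xi\ge|\nu_3|\big(D+\kappa m(y-1)^2\big)$. The bracket is non-decreasing in $p$ for $p\ge1$. It is therefore enough to show that, for all $y$,
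\[
D+\kappa m(y-1)^2+2(1-ay)^2\ge-\tfrac34\delta^2 .
\]
With $u=y-1$, the left-hand side equals
\[
(2a^2+g+\kappa m)u^2-2(2m-g)u+m\ell+(1-\vartheta)g .
\]
Its minimum is $-\Delta$, where
\[
\Delta=\frac{(2m-g)^2}{2a^2+g+\kappa m}-m\ell-(1-\vartheta)g .
\]
We must prove that $\Delta\le\frac34\delta^2$. By $a^2\ell=m-g$ and \eqref{eq:series},
\[
N:=(2m-g)^2-(2a^2+g)(m\ell+g)=2m^2-2(1-m)g-m\ell g\le\tfrac23m^3-m^4\le\tfrac1{48}.
\]

If $a\ge\frac65\delta$, then $\vartheta=0$ and $\kappa\ge\frac13$. So $\kappa m(m\ell+g)\ge\frac23m^3\ge N$, and $\Delta\le0$.

Let $a<\frac65\delta$. Dropping $\kappa$, we have
\begin{equation}\label{eq:Delta}
\Delta\le\frac N{2a^2+g}+\vartheta g\le\frac N{2a^2+g}+\frac g2=(\ell-m)\,\frac{2a^2-g}{2(2a^2+g)} .
\end{equation}
If $a\le\mathrm e^{-1}$, then $g\ge\frac12-\frac32\mathrm e^{-2}>2\mathrm e^{-2}\ge2a^2$, and $\Delta\le0$.

If $a>\mathrm e^{-1}$, then $2a^2+g=\frac12+a^2(\frac32-\ell)>\frac12$ and $\ell-m<\frac35$. When $\vartheta=0$, this gives
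\[
\Delta\le\tfrac1{24}<\tfrac34\big(\tfrac5{6\mathrm e}\big)^2<\tfrac34\delta^2 .
\]
When $\vartheta>0$, we have $a=\delta\le\frac12$. Then $g\ge\frac38-\frac14\log2>\frac15\ge\frac45a^2$, and \eqref{eq:Delta} gives $\Delta\le\frac35\cdot\frac65\delta^2<\frac34\delta^2$.
\end{proof}

\section{An auxiliary convex body}\label{app:B}

We construct here the barrier used in Proposition \ref{prop:gap}. It is essential that the constant does not depend on the curvature of $W$.

\begin{lemma}\label{lem:body}
Let $W\subset B_d$ be regular with $\min_Ws=0$, and assume that it contains a ball of radius $1/d$. Let $F$ be a compact $C^2$ set of diameter at most $d$. Assume that $p=\lambda-t$ satisfies $0<p\le d$ on $F$ and $H\le p$ on $\partial F$. Then the following hold.
\begin{enumerate}
\item[(i)] The convex hull $\hat F$ has inner radius $1/p$ at every boundary point, and $W/d$ is a Minkowski summand of $\hat F$.
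\item[(ii)] There are $\eps=\eps(d)>0$ and a convex body $C$ with $C+B_{4\eps}\subset\hat F$, which has inner radius $1/(p-2\eps)$ at every boundary point.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1.} The hull is a subsolution.

A point $\hat x\in\partial\hat F$ is a convex combination $\sum\beta_ix_i$ of points of $\partial F\cap\partial\hat F$ with the same normal. At $x_i$ we have $0\le\kappa_1\le\kappa_2\le p$. So $\hat F$ has at $\hat x$ the inner radius
\[
\sum\frac{\beta_i}{p(x_i)}\ge\frac1{p(\hat x)} .
\]
In particular $h_{\hat F}-\phi/d$ is convex. This proves (i) and shows that $\hat F$ is $C^{1,1}$.

Moreover $H_{\hat F}\le p$ almost everywhere. At points of $F$ this follows from $F\subset\hat F$. At the other points $\kappa_1=0$ and $\kappa_2\le p$.

\smallskip
\textbf{Step 2.} An inequality along the meridians.

Let $[t_0,T]$ be the range of heights of $\hat F$, and let $k(\theta,t)$ be the support function of its section at height $t$. Put $\xi(t)=\int_{t_0}^tp$. Let $\mathsf t=\xi^{-1}$, which is convex, and let $\eta=\mathsf t'=1/p(\mathsf t)$.

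For fixed $\theta$, define $s(t)$ by $k_t=w_s(\theta,s(t))$. This function is continuous and non-decreasing from $0$ to $b$. By (i) it is Lipschitz, with $s'\le p$. Hence $Q(t)=\xi(t)-s(t)$ is non-decreasing from $0$ to $Q_T=\xi(T)-b$, and $Q_T$ does not depend on $\theta$. We set
\[
Y(\theta)=\int_{t_0}^T\big(k\,Q'-w(\theta,s)\big)\,dt,
\]
which is continuous in $\theta$.

Let $L$ be a smooth planar convex body containing the origin, with radius of curvature $r_L(\theta)$. By the symmetry of the mixed area on each section,
\[
\int_{\partial\hat F}\chi(t)\,h_L(\nu')=\iint\chi(t)\,k\,r_L\,dt\,d\theta
\]
for every continuous $\chi$. The same formula for $\hat F+\rho W$, with $\chi=1$, reads
\[
\int_{\partial\hat F}h_L(\nu')\det(I+\rho A)=\iint(k+\rho w)(1+\rho s')\,r_L\,dt\,d\theta .
\]
We differentiate this at $\rho=0$ and subtract it from the first formula with $\chi=p$. The result is
\[
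\int Y\,r_L\,d\theta=\int_{\partial\hat F}(p-H_{\hat F})\,h_L(\nu')\ge0 .
\]
The measures $r_L\,d\theta$ are dense among the positive measures on $\mathbb S^1$ with barycentre zero. By the Hahn--Banach theorem there is a horizontal vector $v$ with
\begin{equation}\label{eq:Y}
Y(\theta)\ge v\cdot e_\theta\qquad\text{for all }\theta .
\end{equation}

\smallskip
\textbf{Step 3.} Comparison with the bodies \eqref{eq:htau}.

For $0<Q<Q_T$, let $h^Q$ be given by \eqref{eq:htau} with $\tau(c)=\mathsf t(c+Q)$. Fix $\theta$, choose $t_Q$ with $Q(t_Q)=Q$, and put $s_Q=s(t_Q)$.

Consider the function $q\mapsto(h_{\hat F}-h^Q)(e_\theta-qe_3)$. Its derivative at $q=w_s(\theta,s(t))$ is $\mathsf t(s(t)+Q)-t$, which has the sign of $Q-Q(t)$. So the minimum is attained at $q=w_s(\theta,s_Q)$. By \eqref{eq:htau2}, and omitting $\theta$, its value is
\[
k(t_Q)-\eta(s_Q+Q)\,w(s_Q)-\int_{s_Q}^bw(c)\,\eta'(c+Q)\,dc .
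\]
We integrate this over $Q\in(0,Q_T)$. The first two terms give $\int(k-w/p)\,Q'\,dt$. By Fubini's theorem, the last one gives
\[
-\int_{t_0}^T\frac{w\,s'}p\,dt+\int_0^bw(c)\,\eta(c)\,dc .
\]
Since $Q'+s'=p$, we obtain from \eqref{eq:Y}, for all $\theta$ and $q$,
\begin{equation}\label{eq:cont}
\int_0^{Q_T}(h_{\hat F}-h^Q)(e_\theta-qe_3)\,dQ\ge v\cdot e_\theta+\int_0^bw(\theta,c)\,\eta(c)\,dc .
\end{equation}

\smallskip
\textbf{Step 4.} Proof of (ii).

The right-hand side of \eqref{eq:cont} is the support function of a horizontal convex set $D$. Since $\eta\ge1/d$ and $W$ contains a ball of radius $1/d$, the set $D$ contains a disc of radius $c_1=c_1(d)>0$. In particular $Q_T>0$.

Let $\bar C$ be the body \eqref{eq:htau} with profile
\[
\bar\tau(c)=\frac1{Q_T}\int_0^{Q_T}\mathsf t(c+Q)\,dQ .
\]
By \eqref{eq:cont}, $\bar C+D/Q_T\subset\hat F$. Hence $2c_1/d\le Q_T\le d^2$. After a horizontal translation, every point of $\bar C$ is the centre of a horizontal disc of radius $c_1/d^2$ contained in $\hat F$.

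The heights of $\bar C$ lie in $[\bar\tau(0),\bar\tau(b)]$. Both $\bar\tau(0)-t_0$ and $T-\bar\tau(b)$ are at least $Q_T/(2d)$. Join each of the above discs to a highest and a lowest point of $\hat F$. The resulting double cones show that $\bar C+B_{6\eps}\subset\hat F$ for some $\eps=\eps(d)>0$.

By Jensen's inequality $\bar\tau'\ge1/p(\bar\tau)$, so $\bar C$ has inner radius $1/p$. The body $C=\bar C-2\eps e_3$ has the required properties.
\end{proof}

\end{document}
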